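\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\bF}{\mathbb F_2}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{Deciding the vanishing of symplectic cohomology using lines}
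\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the complement of a smooth hyperplane section of a complex projective manifold has zero symplectic cohomology over $\bF$. For a manifold of dimension $n\geq 2$, this happens exactly when the manifold is dual defective, or when the $(n/2-1)$-dimensional part of its variety of lines through a general point has odd degree. No monotonicity is assumed. The proof identifies the Floer strips of a short Lefschetz thimble with perturbations of lines. As an application, we list all surfaces and fourfolds for which the vanishing occurs.
\end{abstract}

\maketitle

\section{Introduction}
Smooth affine varieties are a basic source of examples in symplectic topology. Their main Floer theoretic invariant is symplectic cohomology, a unital ring $SH^*$ \cite{Vit99}. The first question about this ring is whether it is zero. If it is, then the variety contains no closed exact Lagrangian submanifold. If it is not, then the variety is neither subcritical \cite{Cie02} nor flexible \cite{BEE12,MuS18}. Casals and Murphy \cite{CM19} showed that affine varieties can be flexible without being subcritical, so vanishing does not always have a topological explanation.

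The simplest affine varieties are the complements $X\setminus\Sigma$, where $X$ is a projective manifold and $\Sigma$ is a smooth hyperplane section. Recall that $X$ is \emph{dual defective} if its dual variety is not a hypersurface. Biran and Jerby proved that $X\setminus \Sigma$ is then subcritical, and they proved the converse under additional hypotheses \cite[Theorems 6.A and 8.E]{BJ13}. Under monotonicity assumptions, Diogo and Lisi \cite{DL19} described the symplectic chain complex of $X\setminus\Sigma$ by Gromov--Witten invariants. Ganatra and Pomerleano \cite{GP20} constructed a multiplicative spectral sequence converging to $SH^*$, and showed that it degenerates when suitable rational curves are absent. To our knowledge, it has remained open which manifolds $X$ satisfy $SH^*(X\setminus\Sigma)=0$.

In this paper we answer this question for every projective manifold, with coefficients in $\bF$. The answer depends on the parity of one integer, which is read off from the lines through a general point of $X$. In particular, it can be computed from the equations of $X$. We work out examples in Section \ref{sec:examples}. They include, in every even dimension, complements that have zero symplectic cohomology and are not subcritical.

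\subsection{The middle line degree}
Let $X\subset\bP^N$ be a connected complex projective manifold of dimension $n\geq 2$, and let $H$ be the hyperplane class. For $x\in X$, let $\cL_x\subset \bP(T_xX)$ be the set of tangent directions of the lines in $X$ through $x$. If $x$ is general, then $TX$ is globally generated on every line $\ell$ through $x$, the variety $\cL_x$ is smooth, and
\begin{equation}\label{eq:dimlines}
\dim_{[\ell]}\cL_x=-K_X\cdot \ell-2;
\end{equation}
see \cite[Section 1]{Hwa01}. The variety $\cL_x$ may be empty, and its components may have different dimensions.

\begin{definition}
The \textbf{middle line degree} $\nu(X)$ is the sum of the degrees of the components of $\cL_x$ of dimension $n/2-1$, for a general point $x\in X$.
\end{definition}

\begin{remark}\label{rem:nu}
The following properties are immediate.
\begin{itemize}
\item If $n$ is odd, or if $X$ is not covered by lines, then $\nu(X)=0$.
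\item By \eqref{eq:dimlines}, the lines that contribute to $\nu(X)$ have degree zero against $K_X+(n/2+1)H$. Hence $\nu(X)=0$ if this divisor is big.
\item If $X$ is a surface other than a plane, then $\nu(X)$ is the number of lines through a general point.
\end{itemize}
\end{remark}

All homology and Floer groups below have coefficients in $\bF$, and Floer groups are ungraded. We can now state the main theorem.

\begin{theorem}\label{mainthm}
Let $X\subset \bP^N$ be a connected projective manifold of dimension $n\geq 2$, and let $\Sigma$ be a smooth hyperplane section. Then
$$SH^*(X\setminus\Sigma)=0\quad\Longleftrightarrow\quad X\text{ is dual defective or }\nu(X)\text{ is odd}.$$
\end{theorem}

\begin{remark}
The idea of proving vanishing from the first differential in the wrapped Floer complex of a thimble is due to Maydanskiy \cite{May09} and Maydanskiy--Seidel \cite{MS10}. Our local model, and the use of Fourier series to describe its holomorphic sections, go back to Seidel \cite{Sei03}. The multiplicative argument in Proposition \ref{prop:inductive} is an open string analogue of one in \cite{GP20}. Related computations of Rabinowitz Floer homology, for prequantization bundles and their Legendrians, appear in \cite{BKK23,BKK26}. The new step here is the count of strips in Section \ref{sec:lines}.

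We do not study orientations, so we give no criterion over fields of other characteristics. We also do not decide whether $X\setminus\Sigma$ is flexible when $\nu(X)$ is odd.
\end{remark}

\section{Wrapped Floer cohomology}
This section reduces Theorem \ref{mainthm} to computing the dimension of one Floer group. For the foundations of wrapped Floer cohomology, see \cite{AS10,Rit13}.

\subsection{Thimbles of a pencil}\label{ss:thimbles}
Choose a Hermitian metric of positive curvature on $\cO_X(1)$ and a section $s$ defining $\Sigma$. Let $J$ be the complex structure of $X$, and put
$$\varphi=-\log\|s\|^2,\qquad \lambda=-d\varphi\circ J,\qquad W=\{\varphi\leq C\},\quad C\gg 0.$$
Then $(W,\lambda)$ is a Stein domain, and $SH^*(X\setminus\Sigma)$ means $SH^*(W)$. Up to Liouville homotopy, $W$ is independent of the metric, of $C$ and of $\Sigma$.

We may therefore assume that $\Sigma$ belongs to a general pencil of hyperplane sections, with base locus $B$ and associated map $f:X\setminus B\to\bP^1$. Let $\sigma\in \bP^1$ correspond to $\Sigma$. The map $f$ has a critical point if and only if $X$ is not dual defective. Its critical points are nondegenerate and have distinct values. They are also general points of $X$, because the conormal variety is irreducible and dominates $X$. See \cite{Tev05} for these facts.

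An embedded path from a critical value to $\sigma$, avoiding the other critical values, determines a \emph{thimble} $\Delta\subset X\setminus B$. This is a Lagrangian disc with boundary on $\Sigma$. The restriction of $s$ to $\Delta$ is a boundary defining function times a nowhere zero section. Hence $\lambda|_\Delta$ has a primitive which is smooth on the closed disc. Extend this primitive to $X$ and subtract its differential from $\lambda$. For large $C$, we get a Liouville form on $W$ which is linearly homotopic to $\lambda$ and vanishes on $\Delta\cap W$. Thus the wrapped Floer cohomology $HW(\Delta)=HW(\Delta,\Delta)$ is defined. It is unchanged when the metric, the regular value $\sigma$ and the path vary in a smooth family.

\begin{prop}\label{prop:thimbles}
We have $SH^*(W)=0$ if and only if $HW(\Delta)=0$ for every thimble $\Delta$.
\end{prop}
\begin{proof}
Each $HW(\Delta)$ is a unital module over $SH^*(W)$ \cite{Rit13}, which gives one implication.

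For the other, recall that $W$ is deformation equivalent to the total space of the exact Lefschetz fibration defined by $f$ over $\bP^1\setminus\{\sigma\}$ \cite[Section 19]{Sei08}. This total space is obtained from a subcritical domain by attaching one Weinstein $n$-handle for each critical point. The cocores are the thimbles of a distinguished system of paths; see \cite[Section 8]{BEE12} and \cite[Section 6]{GiP17}. By \cite{CDGG}, the symplectic cohomology of a Weinstein domain is isomorphic to the Hochschild homology of the full subcategory of its wrapped Fukaya category formed by the cocores. It is therefore zero if all cocores are zero objects.
\end{proof}

\subsection{Periodic Legendrians and an inductive formula}\label{ss:periodic}
Let $(W,\lambda)$ be any Liouville domain of dimension $2n\geq 4$. Let $A\subset W$ be a Lagrangian disc with $\lambda|_A=0$ and Legendrian boundary $\Lambda$. We call $\Lambda$ \emph{periodic} if, for some $T>0$, the Reeb flow maps $\Lambda$ onto itself at time $T$ and maps it to a disjoint sphere at all times in $(0,T)$. After rescaling $\lambda$, we may take $T=1$.

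For $k\geq 0$, let $HF_k$ be the Floer cohomology of $A$ with itself for a radial Hamiltonian with final slope in $(k,k+1)$. Then $HF_0=H^*(A)=\bF$ is spanned by the unit, and $HW(A)=\varinjlim HF_k$.

\begin{prop}\label{prop:inductive}
If $\Lambda$ is periodic, then one of the following holds.
\begin{itemize}
\item We have $\dim HF_1=1$ and $HW(A)=0$.
\item We have $\dim HF_k=2k+1$ for all $k$, and $HW(A)$ is infinite dimensional.
\end{itemize}
\end{prop}
\begin{proof}
Fix $K\geq 1$ and $0<\eta<1/K$. Let $\rho$ be the radial coordinate on the completion of $W$. Choose a convex function $h(\rho)$ which is zero on $W$, has final slope $1+\eta$, and satisfies $h''>0$ wherever $0<h'<1+\eta$. Let $L_k$ be the image of the completion of $A$ under the time $k$ flow of $h$. For $1\leq k\leq K$, the group $HF_k$ is the Floer cohomology of the pair $L_j,L_{j+k}$, for any $j$.

The intersection $L_0\cap L_k$ consists of the locus $h'=0$ in $L_0$ and one clean copy of $\Lambda$ on each level $kh'=1,\dots,k$. The action $k(\rho h'-h)$ increases strictly along this list. The last sphere is $S=\{\rho_0\}\times\Lambda$, where $h'(\rho_0)=1$. It does not depend on $k$, and its action is $ka$ with $a=\rho_0-h(\rho_0)$. With this sign convention, the differential lowers action, and the action of a product is at most the sum of the actions of the factors.

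A standard contact neighborhood of $\Lambda$ identifies a neighborhood of $S$ with an open subset of $T^*(\bR_{>0}\times\Lambda)$. Since $\Lambda$ is periodic, $L_j$ is there the graph of $j\,d(h(\rho)-\rho)$. The function $h(\rho)-\rho$ has a Morse--Bott minimum along $S$.

Now perturb the Lagrangians slightly to make them transverse. Because $ka$ is linear in $k$, all strips and triangles whose corners are near $S$ have arbitrarily small area. By the monotonicity lemma, they stay in the above neighborhood. These local strips compute $H^*(\Lambda)$ \cite{Poz99}, and the local triangles compute the cup product \cite{FO97}.

The generators away from $S$ form a subcomplex. It computes $HF_{k-1}$, and its inclusion induces the continuation map. We obtain exact triangles
\begin{equation}\label{eq:triangle}
\cdots\to HF_{k-1}\to HF_k\xrightarrow{\ \pi_k\ }H^*(\Lambda)\xrightarrow{\ \delta_k\ }HF_{k-1}\to\cdots .
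\end{equation}
If one factor of a product lies in the subcomplex, then so does the product, by the action inequality. Therefore
\begin{equation}\label{eq:inductive}
\pi_{k+1}(b\cdot b')=\pi_1(b)\cup\pi_k(b')\qquad (b\in HF_1,\ b'\in HF_k,\ k<K).
\end{equation}

Recall that $\dim H^*(\Lambda)=2$. If $\delta_1\neq 0$, then $\dim HF_1=1$ and the unit maps to zero, so $HW(A)=0$. If $\delta_1=0$, then some $b\in HF_1$ has $\pi_1(b)=1$. By \eqref{eq:inductive} and induction, $\pi_k$ is surjective for all $k\leq K$. By \eqref{eq:triangle}, the continuation maps are injective and $\dim HF_k=2k+1$. Since $K$ was arbitrary, the proposition follows.
\end{proof}

\section{Floer theoretic aspect of lines}\label{sec:lines}
In this section $X$ is not dual defective, and $x$ is a critical point of $f$. We show that a thimble at $x$ can be given a periodic boundary, and we compute $HF_1$ for it.

Write $f=s_0/s_1$ with $s_0(x)=0$ and $s_1(x)\neq 0$. Let $y=(y_1,\dots,y_N)$ be affine coordinates on $\bP^N\setminus\{s_1=0\}$ centered at $x$. By the Morse lemma, there is a coordinate ball $U\subset X\setminus\{s_1=0\}$ centered at $x$ on which
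$$f=q(z):=z_1^2+\cdots+z_n^2.$$
Start from the metric with $-\log\|s_1\|^2=\log(1+|y|^2)$. Near $x$, replace this function by its regularized maximum with $c|z|^2+c'$, for small $c,c'>0$. The curvature stays positive. After shrinking $U$, we have $-\log\|s_1\|^2=c|z|^2+c'$ on $U$.

For small $w\in\bC$, put $V_w=\sqrt w\,S^{n-1}\subset U$, where $S^{n-1}\subset\bR^n$ is the unit sphere. If $\gamma$ is a small embedded path starting at $0$, then $L_\gamma=\bigcup_{w\in\gamma}V_w$ is a Lagrangian disc. It is the thimble of $\gamma$.

Given any thimble at $x$, we can slide $\sigma$ along its path and then straighten the path. By Section \ref{ss:thimbles}, it is thus enough to treat the case
$$\sigma=\epsilon,\qquad \gamma_0=[0,\epsilon],\qquad A=L_{\gamma_0}\cap W\subset\bR^n,$$
where $\epsilon>0$ is as small as we wish. The constant $C$ is chosen after $\epsilon$. On $U$ we have
$$\varphi=-\log|q(z)-\epsilon|^2+c|z|^2+c'.$$
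This function is invariant under $O(n)$ and under complex conjugation. In particular, $\lambda|_A=0$.

\begin{lemma}\label{lem:periodic}
The Legendrian $\Lambda=\partial A$ is periodic.
\end{lemma}
\begin{proof}
For $e\in S^{n-1}$, the line $\bC e$ is the fixed locus of the stabilizer of $e$ in $O(n)$. So an $O(n)$-invariant vector field is tangent to all these lines, and its flow permutes the spheres $V_w$. This applies to the Reeb field. The spheres $V_w$ contained in $\partial W$ are parametrized by a small circle around $\epsilon$, and $\Lambda$ is one of them. The Reeb field has no zeros, so it induces a nowhere zero vector field on this circle.
\end{proof}

To compute $HF_1$, take a radial Hamiltonian supported in a thin collar of $\partial W$ inside $W$. By the same symmetry, its flow takes $L_0=A$ to $L_1=L_{\gamma_1}\cap W$, where $\gamma_1$ winds slightly more than once around $\epsilon$. An isotopy of $\gamma_1$ that fixes its initial point and a neighborhood of its other end moves $L_1$ by a compactly supported Hamiltonian isotopy. So we may assume the following.
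\begin{itemize}
\item The paths $\gamma_0$ and $\gamma_1$ meet only at $0$ and $p=\epsilon/2$, and are straight near these points.
\item Their arcs from $0$ to $p$ form a Jordan curve enclosing $\epsilon$. Its exterior $\Omega\subset\bP^1$ has interior angle $\pi/2$ at both corners.
\item We have $\Omega=\epsilon\,\Omega_1$ for a fixed domain $\Omega_1$.
\end{itemize}
Concretely, up to complex conjugation, $\gamma_1$ leaves $0$ upwards, turns left, goes counterclockwise around $[0,\epsilon]$, and crosses $\gamma_0$ downwards at $p$.

The Lagrangians $L_0$ and $L_1$ meet transversally at $x$ and cleanly along $V_p$. We count strips for the integrable structure $J$. The maximum principle keeps them away from $\partial W$, since $\varphi$ is plurisubharmonic and $\lambda$ vanishes on both Lagrangians near $\partial W$.

By exactness, a nonconstant strip $u$ has one end at $x$ and the other on $V_p$. The map $f\circ u$ takes values in $\bP^1\setminus\{\epsilon\}\cong\bC$, and its boundary loop is homotopic in $\gamma_0\cup\gamma_1$ to $\partial\Omega$. By the argument principle, it is a biholomorphism onto $\Omega$. Thus strips modulo translation are sections of $f$ over $\Omega$. We now parametrize these sections.

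For $r>0$, let $E_r=\{|t|\geq r\}\cup\{\infty\}$. Let $\psi:E_1\to\overline{\Omega}_1$ be the Riemann map with $\psi(\zeta)\sim\kappa\zeta$ at infinity, where $\kappa>0$. Write
$$\psi(\zeta)=\kappa\,\zeta\, g(\zeta)^2,\qquad g(\infty)=1,$$
and put $\zeta_0=\psi^{-1}(0)$ and $\zeta_1=\psi^{-1}(1/2)$. The function $g$ is continuous on $E_1$ and holomorphic in its interior. It vanishes only at $\zeta_0$, where $|g|$ is comparable to $|\zeta-\zeta_0|^{1/4}$. Define $r$ by $\kappa\epsilon=2r^2$, and put $t_i=r\zeta_i$.

\begin{definition}
Let $\cM_r$ be the set of continuous maps $u:E_r\to X\setminus B$ which are holomorphic in the interior and satisfy
\begin{equation}\label{eq:section}
f(u(t))=\epsilon\,\psi(t/r)=2r\,t\,g(t/r)^2,\qquad u(t)\in V_{f(u(t))}\ \text{ for }|t|=r.
\end{equation}
Let $\ev:\cM_r\to V_p$ be the map $u\mapsto u(t_1)$.
\end{definition}

Every $u\in\cM_r$ misses $\Sigma$, and so lies in $W$ by the maximum principle. It has finite energy, as the reflection in Lemma \ref{lem:compact} below shows. Hence $\cM_r$ is the space of nonconstant strips modulo translation.

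Suppose that all these strips are regular. Floer theory for clean intersections \cite{Sch16} then computes $HF_1$ from the complex $\bF\langle x\rangle\oplus H^*(V_p)$, whose only differential is given by the class $\ev_*[\cM_r]\in H_*(V_p)$. Therefore
\begin{equation}\label{eq:criterion}
\dim HF_1=1\quad\Longleftrightarrow\quad \ev_*[\cM_r]\neq 0.
\end{equation}

Identify $T_xX$ with $\bC^n$ by the coordinates $z$. Let $\bS\subset\bC^n$ be the set of unit vectors $v$ with $[v]\in\cL_x$. For $v\in\bS$, let $u_v:\bP^1\to X$ be the line $t\mapsto x+tv$, parametrized linearly in the coordinates $y$.

\begin{lemma}\label{lem:compact}
There is $R>0$ such that, for all small $r$, every $u\in\cM_r$ maps $\{r\leq |t|\leq 2R\}$ into $U$. The Laurent expansion
$$\tilde z(t):=\frac{z(u(t))}{g(t/r)}=\sum_{j\in\mathbb Z}a_jt^j$$
and the map $u$ satisfy
\begin{gather}
a_{1-j}=r^{2j-1}\,\overline{a_j}\qquad (j\geq 1),\label{eq:a}\\
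\sum_{j\geq 1}r^{2j-2}|a_j|^2=1,\label{eq:b}\\
s_1(u(\infty))=0.\label{eq:c}
\end{gather}
If $r_k\to 0$ and $u_k\in\cM_{r_k}$, then a subsequence converges to some $u_v$ with $v\in\bS$, locally uniformly on $\bP^1\setminus\{0\}$.
\end{lemma}
\begin{proof}
The map $u$ misses $B$, and the only pole of $f\circ u$ is a simple pole at $\infty$. So the only zero of $s_1\circ u$ is a simple zero at $\infty$. This proves \eqref{eq:c} and shows that $y(u(t))/t$ is holomorphic in the interior of $E_r$. On $|t|=r$ we have $|z|^2=|f|=O(r^2)$, and hence $|y|=O(r)$. The maximum principle gives
\begin{equation}\label{eq:bound}
|y(u(t))|\leq C_0|t|,
\end{equation}
with $C_0$ independent of $r$ and $u$. Choose $R$ so that $X\cap\{|y|\leq 2C_0R\}\subset U$.

For $|t|=r$ and $t\neq t_0$, the boundary condition says that $\tilde z\in\sqrt{2rt}\,S^{n-1}$. Equivalently,
\begin{equation}\label{eq:reflect}
\overline{\tilde z}=\frac rt\,\tilde z,\qquad |\tilde z|^2=2r^2 .
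\end{equation}
By Schwarz reflection, $\tilde z$ extends across the circle away from $t_0$. It is $O(|t-t_0|^{-1/4})$ at $t_0$, so this singularity is removable. Comparing coefficients in the first identity of \eqref{eq:reflect} gives \eqref{eq:a}. By \eqref{eq:a}, the mean of $|\tilde z|^2$ on the circle is $2\sum_{j\geq 1}r^{2j}|a_j|^2$. So the second identity gives \eqref{eq:b}.

By \eqref{eq:bound}, a subsequence of $y(u_k(t))/t$ converges to a bounded holomorphic function on $\bP^1\setminus\{0\}$, which must be constant. Hence $u_k$ converges to a map $t\mapsto x+tv$ with image in $X$, where $v=\lim a_1$. The Cauchy estimates $|a_j|=O(R^{-j})$ and \eqref{eq:b} show that $|v|=1$.
\end{proof}

The holomorphic maps $E_R\to X$ of H\"older class $C^{1,1/2}$ form a Banach manifold, whose tangent vectors at $u$ are the holomorphic sections of $u^*TX$ of the same class \cite{For07}. Let $\cU$ be a small neighborhood of the compact set $\{u_v|_{E_R}: v\in\bS\}$ in this manifold. For $u\in\cU$, define $a_j$ by the Fourier expansion of $z(u(t))/g(t/r)$ on $|t|=R$. We read \eqref{eq:a} as the single equation
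$$\sum_{j\geq 1}\left(a_{1-j}-r^{2j-1}\overline{a_j}\right)t^{1-j}=0$$
in the space of $C^{1,1/2}$ functions on $|t|=R$ with no positive Fourier modes. Since $g(t/r)$ is a convergent power series in $r/t$, the system \eqref{eq:a}--\eqref{eq:c} is smooth in $(u,r)\in\cU\times(-R/2,R/2)$. In particular, it makes sense at $r=0$.

\begin{prop}\label{prop:lines}
For small $r>0$, the system \eqref{eq:a}--\eqref{eq:c} cuts out $\cM_r$ transversally in $\cU$. There is a diffeomorphism $\bS\to\cM_r$, $v\mapsto u_{v,r}$, such that $u_{v,r}\to u_v$ in $\cU$ as $r\to 0$, uniformly in $v$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:compact}, every element of $\cM_r$ restricts to a solution in $\cU$. Conversely, let $u\in\cU$ be a solution. By \eqref{eq:a}, the series $\tilde z$ converges for $r^2/R<|t|<R$. On $|t|=r$ it is $O(r)$ and satisfies the first identity of \eqref{eq:reflect}. By the maximum principle, $z=g(t/r)\tilde z$ maps $\{r\leq|t|\leq R\}$ into the ball $U$. This extends $u$ to $E_r$.

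Since $u$ is close to some $u_v$ on $E_R$, the section $s_1\circ u$ has exactly one zero, which is simple. By \eqref{eq:c}, it is at $\infty$. Hence
$$F(t)=\frac{f(u(t))}{t\,g(t/r)^2}$$
is holomorphic in the interior of $E_r$. Near the boundary we have $F=q(\tilde z)/t$, and on the boundary this equals the real number $|\tilde z|^2/r$. So $F$ is constant, and \eqref{eq:b} shows that $F=2r$. This proves \eqref{eq:section}. It also shows that $f\circ u$ does have a pole at $\infty$, so $u(\infty)\notin B$. Thus $u\in\cM_r$.

Now let $r=0$. Equation \eqref{eq:a} says that $u$ extends to $\bP^1$ with $u(0)=x$. The extension has degree one, so it parametrizes a line. Equations \eqref{eq:b} and \eqref{eq:c} then say that $u=u_v$ for some $v\in\bS$.

The linearization of \eqref{eq:a} at $u_v$ takes a section to the nonpositive part of its Fourier series. Its kernel and cokernel are $H^0$ and $H^1$ of $u_v^*TX\otimes\cO_{\bP^1}(-[0])$. The cokernel is zero because $u_v^*TX$ is globally generated. The kernel contains $du_v(t\partial_t)$ and $du_v(t^2\partial_t)$. The first changes $|a_1|$ and fixes $u(\infty)$. The complex multiples of the second fix $a_1$ and move $u(\infty)$ transversally to $\{s_1=0\}$. So the linearization of the whole system is surjective, with finite dimensional kernel.

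By the implicit function theorem, the solutions $(u,r)$ near the compact set $\bS\times\{0\}$ form a product of $\bS$ with an interval. By Lemma \ref{lem:compact}, this product contains all of $\cM_r$ for small $r$.
\end{proof}

\begin{lemma}\label{lem:regular}
For small $r$, every $u\in\cM_r$ is regular as a Floer strip.
\end{lemma}
\begin{proof}
Let $u=u_{v,r}$, and let $m$ be the dimension of $\cL_x$ at $[v]$. Then $\dim T_u\cM_r=2m+1$. Let $D_u$ be the linearized Floer operator, with the limit in $V_p$ allowed to vary. We show that
$$\dim\ker D_u\leq 2m+2=\ind D_u,$$
which implies that $D_u$ is surjective. Write $w=f(u(t))$ and $g=g(t/r)$. Let $\tau(w)\partial_w$ generate the translations of the strip $\Omega$. This vector field has no zeros in $\Omega$, so the function $\tau$ has a double pole at $\infty$. Near each corner $t_i$, its absolute value is comparable to $|t-t_i|^{1/2}$.

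\emph{The kernel.} An element $\xi\in\ker D_u$ is a holomorphic section of $u^*TX$, continuous on $E_r$. It is tangent to $L_0$ and $L_1$ on the two boundary arcs, vanishes at $t_0$, and is tangent to $V_p$ at $t_1$. The function $df(\xi)/\tau$ is holomorphic in the interior, real on the arcs, and $O(|t-t_i|^{-1/2})$ at the corners. By reflection it is a real constant. After subtracting an infinitesimal translation, we may assume that $df(\xi)=0$.

At a boundary point $z=\sqrt w\,e$, with $e\in S^{n-1}$, we then have $\xi\in\sqrt w\,e^\perp$, where $e^\perp\subset\bR^n$. So $\xi/g$ satisfies the first identity of \eqref{eq:reflect}, has a removable singularity at $t_0$, and is orthogonal to $\tilde z$ on the circle. Hence $\xi$ solves the linearizations of \eqref{eq:a} and \eqref{eq:b}. It solves that of \eqref{eq:c} because $df(\xi)=0$ at $\infty$. By Proposition \ref{prop:lines}, $\xi\in T_u\cM_r$. Therefore $\dim\ker D_u\leq 2m+2$.

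\emph{The index.} The coordinates $z$ trivialize $u^*TX$ near the boundary. The relative Chern number is $\deg u_v^*TX$, which is $m+2$ by \eqref{eq:dimlines}. Thus
$$\ind D_u=2(m+2)+\ind D^0,$$
where $D^0$ is the operator on the trivial bundle with the same boundary conditions. These conditions are
$$\sqrt w\,e^\perp\oplus \frac{\tau}{\sqrt w}\,\bR e .$$
The vector $e=\tilde z/\sqrt{2rt}$ is a continuous function on the boundary circle cut open at $t_0$. Near $t_0$ the boundary conditions do not depend on $e$, since both paths are straight there. So we can deform $e$ to a constant without changing the index. Then $D^0$ splits into $n$ scalar problems.
\begin{itemize}
\item There are $n-1$ problems with boundary condition $\sqrt w\,\bR$. Division by $g$ turns each into the problem on the closed disc $E_r$ with boundary condition $t^{1/2}\bR$. This has Maslov index $-1$, and so Fredholm index $0$.
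\item There is one problem with boundary condition $(\tau/\sqrt w)\bR$. Division by $\tau/g$ turns it into the problem on $E_r$ with boundary condition $t^{-1/2}\bR$ and a double zero at $\infty$. The Maslov index is $1$, so the Fredholm index is $2-4=-2$.
\end{itemize}
The factors $g$ and $\tau/g$ vanish at the corners to order at most $1/2$. The singularities that they create are therefore removable by reflection, and the divisions identify kernels and cokernels. We conclude that $\ind D^0=-2$ and $\ind D_u=2m+2$.
\end{proof}

\begin{lemma}\label{lem:degree}
For small $r$, we have $\ev_*[\cM_r]=\nu(X)\,[V_p]$ in $H_*(V_p)$.
\end{lemma}
\begin{proof}
By \eqref{eq:a}, we have $\tilde z(t_1)=r(\overline{a_1}+\zeta_1a_1)+O(r^2)$. Identifying $V_p$ with $S^{n-1}$, we get
$$\ev(u)=\frac{\tilde z(t_1)}{\sqrt{2rt_1}}=\sqrt2\,\re\left(\sqrt{\zeta_1}\,a_1\right)+O(r).$$
The hyperplane $\{s_0=0\}$ is tangent to $X$ at $x$, so it contains every line of $X$ through $x$. Hence $q(v)=0$ for $v\in\bS$, which gives $|\re v|=1/\sqrt2$. The set $\bS$ is invariant under multiplication by unit complex numbers, and $a_1\to v$ along $u_{v,r}$. So $\ev$ is homotopic to
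$$\Phi:\bS\to S^{n-1},\qquad v\mapsto\sqrt2\,\re v .$$

Let $\cL'$ be a component of $\cL_x$ of dimension $m$, and let $\bS'\subset\bS$ be the circle bundle over it. Since $\dim\bS'=2m+1>0$, we have $\Phi_*[\bS']=0$ unless $m=n/2-1$.

Suppose that $m=n/2-1$. The map $\Phi$ is odd, so its degree mod $2$ on $\bS'$ equals that of the induced map $\bS'/\{\pm1\}\to\bR\bP^{n-1}$. This is the value of $\alpha^{n-1}$ on the fundamental class, where $\alpha\in H^1(\bS'/\{\pm 1\})$ classifies the double cover. Now $\bS'/\{\pm1\}$ is the real projectivization of the complex line bundle $\cO(-1)$ on $\cL'$. The projective bundle relation says that $\alpha^2$ is the pullback of the hyperplane class $\beta$ of $\cL'$, and $\alpha$ has degree one on the fibers. Therefore $\alpha^{n-1}=\alpha\beta^m$ evaluates to $\deg\cL'$ mod $2$. Summing over the components proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
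If $X$ is dual defective, then there are no thimbles, and $SH^*(W)=0$ by Proposition \ref{prop:thimbles}. This case also follows from \cite{BJ13,Cie02}.

Suppose that $X$ is not dual defective, so that there is at least one thimble. Let $\Delta$ be any thimble and let $x$ be its critical point. Then $HW(\Delta)\cong HW(A)$ for the disc $A$ constructed above at $x$. By Lemma \ref{lem:periodic} and Proposition \ref{prop:inductive}, $HW(A)=0$ if and only if $\dim HF_1=1$. Lemma \ref{lem:regular} allows us to apply \eqref{eq:criterion}. Together with Lemma \ref{lem:degree}, it shows that $\dim HF_1=1$ if and only if $\nu(X)$ is odd.

Thus $HW(\Delta)$ is zero for every thimble if $\nu(X)$ is odd, and is infinite dimensional for every thimble if $\nu(X)$ is even. The theorem follows from Proposition \ref{prop:thimbles}.
\end{proof}

\begin{cor}
If $n$ is odd, then $SH^*(X\setminus\Sigma)=0$ if and only if $X\setminus\Sigma$ is flexible, and this holds if and only if $X$ is dual defective.
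\end{cor}
\begin{proof}
If $X$ is dual defective, then $X\setminus\Sigma$ is subcritical \cite{BJ13}, and hence flexible. Flexible domains have zero symplectic cohomology \cite{BEE12,MuS18}. Since $\nu(X)=0$, the remaining implication is Theorem \ref{mainthm}.
\end{proof}

\section{An algorithm and examples}\label{sec:examples}
We now turn Theorem \ref{mainthm} into a test that starts from equations, and apply it.

\subsection{Algorithm for deciding the vanishing}
\begin{itemize}
\item Input: Equations for a projective manifold $X$ of dimension $n\geq 2$.
\item Output: Whether $SH^*(X\setminus\Sigma)$ is zero.
\item Procedure:
\begin{enumerate}
\item Choose a general point $x\in X$ and a general hyperplane tangent to $X$ at $x$. If the equation of the hyperplane has degenerate Hessian on $X$ at $x$, return ``zero''.
\item Write the equations of $X$ in affine coordinates centered at $x$. Let $Z\subset\bP^{N-1}$ be the common zero set of all their homogeneous parts.
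\item Add the degrees of the components of $Z$ of dimension $n/2-1$. Return ``zero'' if the sum is odd, and ``nonzero'' otherwise.
\end{enumerate}
\end{itemize}

\begin{proof}[Proof of Correctness]
The Hessian in the first step is degenerate exactly when $X$ is dual defective, by Katz's dimension formula \cite{Tev05}. The set $Z$ is $\cL_x$, so the last step computes $\nu(X)$. Now apply Theorem \ref{mainthm}.
\end{proof}

\subsection{Examples}

\begin{example}
In the following cases $X$ is not dual defective, and $X\setminus\Sigma$ is a cotangent bundle. Here $Q^n$ is the smooth quadric and $v_2$ is the quadratic Veronese embedding.
$$
\begin{array}{cccc|c}
X & n & X\setminus\Sigma & \cL_x & \nu(X)\\
\hline
Q^n,\ n\geq 3 & n & T^*S^n & Q^{n-2} & 0\\
v_2(\bP^n) & n & T^*\bR\bP^n & \emptyset & 0\\
\bP^k\times\bP^k & 2k & T^*\bC\bP^k & \bP^{k-1}\sqcup\bP^{k-1} & 2\\
\Gr(2,2k+2) & 4k & T^*\mathbb H\bP^k & \bP^1\times\bP^{2k-1} & 0
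\end{array}
$$
Each value of $\nu(X)$ is even. This agrees with Viterbo's theorem, which identifies the symplectic cohomology of a cotangent bundle with the homology of a free loop space.
\end{example}

\begin{example}
Let $Y$ be a projective manifold of dimension $k\geq 1$ which is not a linear space, and let $X=\bP^k\times Y$ in its Segre embedding. Every line in $X$ lies in one of the two factors. The first factor contributes a linear $\bP^{k-1}$ to $\cL_x$. The second contributes only components of smaller dimension, because $Y$ is not linear. Hence $\nu(X)=1$ and $SH^*(X\setminus\Sigma)=0$.

A general $\Sigma$ is given by $k+1$ sections of $\cO_Y(1)$ without a common zero. So $X\setminus\Sigma$ is a $\bC^k$-bundle over $Y$, and $H_{2k}(X\setminus\Sigma)\neq0$. Thus $X\setminus\Sigma$ is not subcritical. Note the contrast with the case $Y=\bP^k$ above.
\end{example}

\begin{example}
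Let $X_n$ be a general $n$-dimensional linear section of $\Gr(2,5)\subset\bP^9$. Then $\cL_x$ is a linear section of the Segre threefold, and we obtain the following table.
$$
\begin{array}{cccc|c}
n & \cL_x & \text{dual defective} & \nu(X_n) & SH^*\\
\hline
6 & \bP^1\times\bP^2 & \text{yes} & 0 & 0\\
5 & \text{cubic scroll} & \text{yes} & 0 & 0\\
4 & \text{twisted cubic} & \text{no} & 3 & 0\\
3 & \text{three points} & \text{no} & 0 & \neq 0\\
2 & \emptyset & \text{no} & 0 & \neq 0
\end{array}
$$
\end{example}

\subsection{Surfaces and fourfolds}
In low even dimensions, the classification of varieties covered by lines makes the criterion completely explicit. Scrolls and quadric fibrations are meant in the sense of adjunction theory \cite{BS95}.

\begin{cor}
Let $X$ be a projective manifold of dimension $n$.
\begin{itemize}
\item If $n=2$, then $SH^*(X\setminus\Sigma)=0$ if and only if $X$ is a plane, or a scroll over a curve other than the quadric surface.
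\item If $n=4$, then $SH^*(X\setminus\Sigma)=0$ if and only if $X$ is a linear space, a scroll over a curve or a surface, or the del Pezzo fourfold of degree $5$.
\end{itemize}
\end{cor}
\begin{proof}
The only dual defective smooth surface is the plane. Any other smooth surface covered by lines is a scroll. A scroll has one line through a general point, except for the quadric, which has two. This proves the first statement.

Let $n=4$. By \cite[Sections 7.2 and 7.3]{BS95}, one of the following holds.
\begin{enumerate}
\item The manifold $X$ is a linear space, a quadric, or a scroll over a curve.
\item The divisor $K_X+3H$ is nef and not big, and $X$ is a del Pezzo fourfold, a quadric fibration over a curve, or a scroll over a surface. In the last two cases, $K_X+3H$ is the pullback of an ample divisor on the base.
\item The divisor $K_X+3H$ is nef and big.
\end{enumerate}
In case (1), linear spaces and scrolls are dual defective, while the quadric is not and has $\nu=0$.

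A dual defective $n$-fold contains lines with $-K_X\cdot\ell>n/2+1$ \cite{Ein86}. So $X$ is not dual defective in cases (2) and (3). In case (3), we have $\nu(X)=0$ by Remark \ref{rem:nu}.

For the fibrations in case (2), the lines that contribute to $\nu(X)$ are those contained in a fiber. They form a conic in $\bP(T_xX)$ for a quadric fibration, and a line for a scroll. Thus $\nu(X)$ is $2$ and $1$, respectively. Finally, the del Pezzo fourfolds with $H$ very ample are the cubic, the intersection of two quadrics, the linear section of $\Gr(2,5)$, and $\bP^2\times\bP^2$ \cite{Fuj90}. For these, $\cL_x$ is a curve of degree $6$, $4$, $3$ and $2$, respectively. The second statement follows from Theorem \ref{mainthm}.
\end{proof}

\end{document}
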